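\documentclass[12pt]{amsart}
\usepackage[margin=2.0cm]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage{cite}

\newcommand{\R}{{\mathbb R}}
\newcommand{\sfe}{S^{n-1}}
\newcommand{\QED}{\hfill Q.E.D.\medskip}
\newcommand{\pf}{\noindent\emph{Proof. }}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{The centro-affine Minkowski problem for generic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The centro-affine Minkowski problem is the critical case $p=-n$ of the $L_p$ Minkowski problem. For a measure with density $f$ it is the Monge-Amp\`ere equation
\[
h^{n+1}\det(\nabla^2h+hI)=f\quad\text{ on $\sfe$,}
\]
which does not always have a solution. We prove, in every dimension and with no symmetry assumption, that the problem is solvable for an open and dense set of data. This holds among measures, among positive continuous functions and among positive $C^1$ functions, and it fails in $C^{1,\alpha}$ for every $\alpha\in(0,1)$. We deduce that for $n\geq3$ every positive smooth function on $\sfe$ is the centro-affine curvature of a convex embedding.
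\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$, and let $K$ be a \emph{convex body} in $\R^n$, that is, a compact convex set with interior points. We denote by $h_K$ its support function and by $S_K$ its \emph{surface area measure}. Thus $S_K(\omega)$ is the area of the set of boundary points of $K$ having an exterior unit normal in the Borel set $\omega\subset\sfe$. Minkowski's theorem says that a finite Borel measure on $\sfe$ is of the form $S_K$ exactly when it has barycentre at the origin $o$ and is not concentrated on a great subsphere. The body is then unique up to translation (see Schneider \cite[Chapter 8]{SCH}).

In Lutwak's $L_p$ Minkowski problem \cite{Lut} one prescribes the measure $h_K^{1-p}\,dS_K$ instead, where $o\in K$. For negative $p$ above $-n$, the following is known from \cite{CW} and \cite{BBCY}. Here $\sigma$ is the $(n-1)$-dimensional Hausdorff measure on $\sfe$.

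\begin{theorem}[Chou and Wang; Bianchi, B\"or\"oczky, Colesanti and Yang]
\label{subcritical}
If $-n<p<0$, then every non-zero measure $f\,d\sigma$ with $0\leq f\in L_{\frac n{n+p}}(\sfe)$ equals $h_K^{1-p}\,dS_K$ for some convex body $K$ containing $o$.
\end{theorem}

Bianchi, B\"or\"oczky and Colesanti \cite{BBC} extended this to the Orlicz setting. For $p<-n$, Guang, Li and Wang \cite{GLW1} proved existence when $f$ lies between two positive constants.

This paper is about the remaining exponent $p=-n$. The \emph{centro-affine Minkowski problem}, posed by Chou and Wang \cite{CW}, asks for which measures $\mu$ there is a convex body $K$ containing $o$ with
\begin{equation}
\label{eqmu}
h_K^{n+1}\,dS_K=d\mu.
\end{equation}
If $d\mu=f\,d\sigma$, then this is the weak form of the equation
\begin{equation}
\label{eqf}
h^{n+1}\det(\nabla^2h+hI)=f
\end{equation}
for $h=h_K$, where $\nabla^2$ is the covariant Hessian on $\sfe$. The number $1/f(u)$ is the \emph{centro-affine curvature} of $\partial K$ at the point with normal $u$. The problem is invariant under the non-compact group $SL(n)$, and there is no analogue of Theorem~\ref{subcritical}. Indeed, Chou and Wang showed that a solution for a positive $f\in C^1(\sfe)$ satisfies
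\begin{equation}
\label{KW}
\int_{\sfe}\langle Au,\nabla f(u)\rangle\,h(u)^{-n}\,d\sigma(u)=0\qquad\mbox{for every $n\times n$ matrix $A$.}
\end{equation}
So there is no solution if some function $\langle Au,\nabla f\rangle$ is non-negative and not identically zero.

In the plane, sufficient conditions were found by Ai, Chou, Wei \cite{ACW} and Jiang, Wang, Wei \cite{JWW}. For $n\geq3$, the existence theorems known to us concern symmetric or discrete data. We mention Lu, Wang \cite{LW} for rotational symmetry, Jian, Lu, Zhu \cite{JLZ} for mirror symmetry, Zhu \cite{Zhu} for discrete measures in general position, and Shan \cite{Shan} for discrete measures with antipodal support. Li \cite{LiQR} constructed a H\"older continuous $f$ with infinitely many solutions. A variant in which the curvature is prescribed as a function on $\R^n$ is treated in \cite{JLW} and \cite{GLW2}.

These results leave a basic question open: is solvability of \eqref{eqmu} the rule or the exception? We answer it in all dimensions. Let $\mathcal M$ be the set of finite Borel measures on $\sfe$, with the topology of weak convergence.

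\begin{theorem}
\label{main}
For $n\geq2$ and $m\geq1$, there exists an open set $\mathcal U_m\subset\mathcal M$ with the following properties.
\begin{description}
\item[(i)] For every $\mu\in\mathcal U_m$, at least $m$ convex bodies $K$ with $o\in{\rm int}\,K$ satisfy \eqref{eqmu}.
\item[(ii)] Every positive $f\in C^1(\sfe)$ is the limit in $C^1(\sfe)$ of positive $C^\infty$ functions $f_j$ with $f_j\,d\sigma\in\mathcal U_m$.
\end{description}
In addition, the same statement holds within the class of even measures, even functions and origin-symmetric bodies.
\end{theorem}

Hence the solvable data contain an open dense subset of $\mathcal M$, of the positive functions in $C(\sfe)$, and of the positive functions in $C^1(\sfe)$. By Baire's theorem, a typical element of each of these three spaces has infinitely many solutions. The next theorem shows that $C^1$ is the exact threshold in the H\"older scale.

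\begin{theorem}
\label{sharp}
Let $n\geq2$ and $\alpha\in(0,1)$, and let $f_*(u)=\sum_{i=1}^nd_iu_i^2$ with distinct positive $d_1,\dots,d_n$. Then $f_*$ has a neighbourhood in $C^{1,\alpha}(\sfe)$ consisting of functions $f$ for which \eqref{eqf} has no weak solution.
\end{theorem}

The neighbourhood includes non-even functions, for which the sign test coming from \eqref{KW} need not apply. In fact, that test does not characterize solvability in any dimension.

\begin{corollary}
\label{notsufficient}
For $n\geq2$ there is a positive $f\in C^\infty(\sfe)$ such that \eqref{eqf} has no weak solution, although $\langle Au,\nabla f\rangle$ changes sign whenever $A$ is not a multiple of the identity.
\end{corollary}

One may also prescribe the curvature on a parametrizing sphere, without requiring that the parameter be the normal. For the Gauss curvature this is the generalized Minkowski problem solved by Gluck \cite{Glu}. Theorem~\ref{main} yields a complete solution of its centro-affine version for $n\geq3$.

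\begin{corollary}
\label{embedding}
For $n\geq3$ and any positive $\kappa\in C^\infty(\sfe)$, there is a smooth embedding $X$ of $\sfe$ onto the boundary of a convex body containing $o$ in its interior, such that the centro-affine curvature at $X(u)$ is $\kappa(u)$ for all $u\in\sfe$.
\end{corollary}

We do not obtain a condition that decides solvability for each individual $\mu$, and that form of the problem remains open. Our results have predecessors in the problem of prescribing scalar curvature on the sphere. There the analogue of \eqref{KW} and the use of diffeomorphisms are due to Kazdan, Warner \cite{KW1,KW2}, solvability up to finitely many multipliers to Aubin \cite{Aub}, and density theorems to Bourguignon, Ezin \cite{BE} and Li \cite{LiYY}.

Section~\ref{secsketch} outlines the argument, which develops the method of \cite{BBC}, and explains how the remaining sections fit together.

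\section{Notation}

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for Euclidean scalar products and norms, $V$ for volume, $B^n$ for the unit ball, and $\kappa_n=V(B^n)$. Points of $\R^n$ are written $y=(y',y_n)$ with $y'\in\R^{n-1}$. We set $\Omega_\pm=\{u\in\sfe:\pm u_n>0\}$, and $\sigma'$ is the $(n-2)$-dimensional Hausdorff measure on the equator $\sfe\cap e_n^\bot$. Integrals with no domain indicated are over the support of the measure. For a function $h$ on $\sfe$ and $\xi\in\R^n$, we abbreviate $h-\langle\xi,\cdot\rangle$ to $h-\xi$, so that $h_K-\xi=h_{K-\xi}$.

Support functions are extended to $\R^n\setminus\{o\}$ with homogeneity of degree one, and data such as $f$ with homogeneity of degree zero. The Euclidean gradient is $D=(D',\partial_n)$; thus $Df=\nabla f$ on $\sfe$. We put
\[
F(h)=h^{n+1}\det(\nabla^2h+hI),
\]
and let $\mathcal S$ be the convex set of positive $h\in C^\infty(\sfe)$ with $\nabla^2h+hI$ positive definite. The following standard formulae hold for $T\in GL(n)$:
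\begin{align}
\label{equivariance}
F(h\circ T)&=(\det T)^2\,F(h)\circ T,\\
\label{change}
\int G\circ T\,d\sigma&=|\det T|^{-1}\int G\,d\sigma&&\mbox{if $G$ is homogeneous of degree $-n$,}\\
\label{div}
\int\partial_iG\,d\sigma&=0&&\mbox{if $G$ is homogeneous of degree $1-n$.}
\end{align}
In \eqref{div}, which is the divergence theorem on an annulus, $G$ is locally Lipschitz away from $o$.

\section{Sketch of the proof of Theorem~\ref{main}}
\label{secsketch}

The method of \cite{BBC}, which has its roots in \cite{CW} and \cite{BBCY}, is to minimize an energy over the choice of a centre $\xi\in{\rm int}\,K$, and then to maximize over the bodies of a given volume. The Blaschke-Santal\'o inequality controls the maximum. When the extremal configuration threatens to degenerate, the energy is modified so as to prevent this, and the modification is removed in the limit.

For $p=-n$ the energy is $\int fh_{K-\xi}^{-n}\,d\sigma$. It is still bounded after minimizing in $\xi$, but maximizing sequences can escape along the orbits of $SL(n)$, and in general there is no maximizer (see Lu \cite{Lu}). We therefore look for very flat solutions, and use the modification of the energy to hold their linear position in place.

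After the change of variables $T_\delta y=(\delta y',y_n)$, a smooth $f$ is close to the function $f_0$ that equals $f(\pm e_n)$ on $\Omega_\pm$. Their distance in $L_1$ is $O(\delta\log\frac1\delta)$. For $f_0$ the max-min problem can be solved exactly by a Blaschke-Santal\'o inequality for half-spaces, and the maximizers form a finite-dimensional family. We subtract from the energy a penalty of order $\delta\log\frac1\delta$ that selects one member of this family. The penalized problem has a local maximizer, and it solves \eqref{eqf} with finitely many multiplier terms added to $f$.

The main point is to make these terms small in $C^1$. Those that fix the shape of the body are spread over all distances from the poles between $\delta$ and $1$, which absorbs the logarithm. Those that fix its axis are estimated afterwards by \eqref{KW}. This works if $e_n$ is a critical point of $\sqrt{f(u)}+\sqrt{f(-u)}$.

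The optimal centre is used again to prove openness. It produces a measure with barycentre $o$, so that Minkowski's theorem turns \eqref{eqmu} into a fixed point problem that depends continuously on $\mu\in\mathcal M$.

Section~\ref{secprelim} collects basic estimates and solves the problem for $f_0$. Sections~\ref{secextremal} and \ref{secvariation} prove density, and Section~\ref{secnondeg} proves openness. Theorem~\ref{main} and Corollary~\ref{embedding} follow in Section~\ref{secmain}, while Theorem~\ref{sharp} and Corollary~\ref{notsufficient} are proved in Section~\ref{secsharp}.

\section{Some preliminary estimates}
\label{secprelim}

The first lemma is essentially contained in \cite{CW}. We include the short argument.

\begin{lemma}
\label{basic}
Let $f\in C^1(\sfe)$ be positive, and let $h=h_K$ be a weak solution of \eqref{eqf}.
\begin{description}
\item[(i)] We have $o\in{\rm int}\,K$. If $f\in C^{k,\alpha}$ with $k\geq0$ and $\alpha\in(0,1)$, then $h\in C^{k+2,\alpha}$ and $\nabla^2h+hI$ is positive definite.
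\item[(ii)] The identity \eqref{KW} holds.
\item[(iii)] There is a positive definite symmetric $T$ with $1\leq h\circ T\leq C$ on $\sfe$, where $C$ depends only on $n$ and on an upper bound for $\max f/\min f$.
\end{description}
\end{lemma}
\pf If $o\in\partial K$ and $v$ is an exterior unit normal there, then $h(u)\leq{\rm diam}\,K\cdot\|u-v\|$. The set $\{h=0\}$ is $\sigma$-null as $f>0$, and so $S_K(\sfe)\geq\int fh^{-n-1}d\sigma=\infty$, which is absurd. Thus $S_K$ has the positive Lipschitz density $fh^{-n-1}$. The rest of (i) follows from Caffarelli's regularity theory \cite{Caf1,Caf2} and Schauder estimates.

Apply \eqref{div} to $G=y_jfh^{-n}$. This gives
\[
\int u_j\,\partial_if\,h^{-n}\,d\sigma=n\int u_j\,\partial_ih\,dS_K-\delta_{ij}\int h\,dS_K.
\]
Both terms on the right equal $\delta_{ij}\,nV(K)$ by the divergence theorem in $K$, proving (ii).

For (iii), John's theorem and \eqref{equivariance} allow us to assume that $x+B^n\subset K\subset x+nB^n$ for some $x$. Then $K\subset2nB^n$. By H\"older's inequality,
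\[
\int f\,d\sigma=\int h^{n+1}\,dS_K\geq\frac{(nV(K))^{n+1}}{S_K(\sfe)^n},
\]
so $\min f$ is bounded from below. Since $\int fh^{-n}d\sigma=nV(K)$, the integral $\int h^{-n}d\sigma$ is bounded from above. As $h$ is $2n$-Lipschitz, this gives a positive lower bound on $\min h$. Rescaling and the polar decomposition yield $T$. \QED

We now fix $a_+,a_->0$ and define
\[
f_0(y)=a_\pm^2,\qquad h_0(y)=\sqrt{\|y'\|^2+a_\pm^2y_n^2}\qquad\mbox{for $\pm y_n>0$.}
\]
Extended by continuity, $h_0$ is the support function of a body $K_0$ made of two half-ellipsoids with common base $B^{n-1}$ and heights $a_\pm$. Its volume is $V_0=\kappa_n(a_++a_-)/2$. From \eqref{change} we get
\begin{equation}
\label{model}
\int_{\Omega_\pm}h_0^{-n}\,d\sigma=\frac{n\kappa_n}{2a_\pm},\qquad
\int f_0h_0^{-n}\,d\sigma=nV_0,\qquad
\int u\,f_0h_0^{-n-1}\,d\sigma=o.
\end{equation}

We use the functional Blaschke-Santal\'o inequality of Ball and of Artstein-Avidan, Klartag, Milman in the following form (see \cite{AKM} and \cite{Leh}).

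\begin{lemma}
\label{functional}
Let $G,H:\R^k\to(0,\infty)$ be continuous and integrable, with $G(x)H(y)\leq e^{-\langle x,y\rangle}$ for all $x,y$. Assume that $G$ is even, or that $G$ is log-concave with barycentre $o$. Then $\int G\cdot\int H\leq(2\pi)^k$. Equality implies $G(x)=c\,e^{-\langle Qx,x\rangle/2}$ and $H(y)=c^{-1}e^{-\langle Q^{-1}y,y\rangle/2}$ for some $c>0$ and positive definite $Q$.
\end{lemma}

The inequality in the next statement is a variant of one by Meyer and Pajor \cite{MP}, and the reduction of dimension in its proof is Lehec's \cite{Leh}. We need the hyperplane in the dual space to be prescribed, and we need the equality case.

\begin{prop}
\label{twovalued}
Every convex body $K$ has an interior point $\xi$ such that
\[
V(K)\int f_0\,h_{K-\xi}^{-n}\,d\sigma\leq nV_0^2,
\]
and equality implies that there are $c>0$, $w\in\R^{n-1}$ and a positive definite symmetric $M$ with
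\begin{equation}
\label{family}
h_{K-\xi}(y)=c\,h_0\big(M^{-1}(y'-y_nw),\,y_n\big).
\end{equation}
\end{prop}
\pf Put the centroid of $K$ at $o$, let $\theta=a_+/(a_++a_-)$, and consider the compact convex set
\[
Z=\Big\{\int_Kx\,g(x)\,dx:\ 0\leq g\leq1,\ \int_Kg=\theta V(K)\Big\}.
\]
The choices $g=\theta+\langle z,\cdot\rangle$ with small $z$ show that $o\in{\rm int}\,Z$. Take $t>0$ with $te_n\in\partial Z$, and an exterior normal $v$ to $Z$ at this point; then $v_n>0$. The only admissible $g$ maximizing $\int_K\langle x,v\rangle g$ is the indicator of a cap $K_+=K\cap\{\langle\cdot,v\rangle\geq s\}$. Hence $K_+$ and the complementary cap $K_-$ have their centroids on $\R e_n$, and their volumes are in the ratio $a_+:a_-$.

Let $\xi$ be the point where the segment joining these centroids meets the cutting hyperplane. Translate $\xi$ to $o$, and apply the shear $x\mapsto(x',\langle x,v\rangle/v_n)$. It fixes $e_n$, preserves volume, and its transpose $y\mapsto(y'+y_nv'/v_n,y_n)$ preserves $f_0$. By \eqref{change}, we may therefore assume that $\xi=o$ and $K_\pm=K\cap\{\pm x_n\geq0\}$.

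Let $\varphi$ be half the square of the gauge function of $K$, so that $\varphi(x)+\frac12h_K(y)^2\geq\langle x,y\rangle$. Set
\[
G_\pm(x')=\int_0^\infty e^{-\varphi(x',\pm s)}\,ds,\qquad
H_\pm(y')=\int_0^\infty e^{-h_K(y',\pm t)^2/2}\,dt.
\]
Lemma~\ref{functional} with $k=1$, applied to the even extensions of the integrands, yields
\begin{equation}
\label{onedim}
G_\pm(x')H_\pm(y')\leq\frac\pi2\,e^{-\langle x',y'\rangle}.
\end{equation}
The function $G_\pm$ is log-concave by Pr\'ekopa's theorem. Polar coordinates show that $\int x'G_\pm$ is a multiple of $\int_{K_\pm}x'\,dx=o$, and that
\[
\int G_\pm=\frac{(2\pi)^{n/2}}{\kappa_n}V(K_\pm),\qquad
\int H_\pm=\frac{(2\pi)^{n/2}}{n\kappa_n}\int_{\Omega_\pm}h_K^{-n}\,d\sigma.
\]
Lemma~\ref{functional} with $k=n-1$ now gives $V(K_\pm)\int_{\Omega_\pm}h_K^{-n}d\sigma\leq n\kappa_n^2/4$. Multiplying by $a_\pm(a_++a_-)$ and adding, we obtain the inequality.

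If equality holds, then $G_\pm$ is a centred Gaussian, and for every $x'$ there is a $y'$ giving equality in \eqref{onedim}. The equality case for $k=1$ shows that $\varphi(x',\pm s)=\varphi(x',0)+c_\pm(x')s^2$ for $s\geq0$. Letting $s\to\infty$ and using homogeneity, we find $c_\pm(x')=\varphi(\pm e_n)$. Thus $G_+$ is a multiple of $e^{-\varphi(\cdot,0)}$, and $\varphi(\cdot,0)$ is a quadratic form. So $K_\pm$ are half-ellipsoids with a common base and axis $\R e_n$, with heights in the ratio $a_+:a_-$. Undoing the shear gives \eqref{family}. \QED

Finitely many moments single out $h_0$ in the family \eqref{family}.

\begin{lemma}
\label{moments}
Let $h$ be of the form \eqref{family}, and let the corresponding body have volume $V_0$. If
\[
\int u'\otimes u'\,(h^{-n}-h_0^{-n})\,d\sigma'=0\quad\mbox{and}\quad\int u_nu'\,(h^{-n}-h_0^{-n})\,d\sigma=o,
\]
then $h=h_0$.
\end{lemma}
\pf The volume condition says that $c^n=\det M$. By \eqref{change} in dimension $n-1$, the first hypothesis becomes
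\begin{equation}
\label{Mmoment}
\int\frac{Mu'\otimes Mu'}{\|Mu'\|}\,d\sigma'=\int u'\otimes u'\,d\sigma'.
\end{equation}
We may assume that $M={\rm diag}(m_1,\dots,m_{n-1})$. For $i\neq j$, the integral of $(m_i^2u_i^2-m_j^2u_j^2)/\|Mu'\|$ is strictly increasing in $m_i$, and it vanishes when $m_i=m_j$. So \eqref{Mmoment} forces $M$ to be scalar, and then $M=I$ and $c=1$.

Now $h(u)^2=\|u'\|^2+(\|w\|^2+a_\pm^2)u_n^2-2u_n\langle w,u'\rangle$ on $\Omega_\pm$. Pairing $(u',u_n)$ with $(-u',u_n)$, we see that $\int u_nu'h_0^{-n}d\sigma=o$, and that $\int u_n\langle w,u'\rangle h^{-n}d\sigma>0$ unless $w=o$. \QED

\section{The extremal problem related to Theorem~\ref{main}}
\label{secextremal}

In this section and the next, $f\in C^\infty(\sfe)$ is a fixed positive function. Choose coordinates so that $\sqrt{f(u)}+\sqrt{f(-u)}$ is maximal at $e_n$, and use the notation of Section~\ref{secprelim} with $a_\pm=\sqrt{f(\pm e_n)}$. The vanishing of the gradient at $e_n$ means that
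\begin{equation}
\label{critical}
D'f(\pm e_n)=a_\pm\ell\qquad\mbox{for some $\ell\in\R^{n-1}$.}
\end{equation}
For $\delta\in(0,\frac12)$, let
\[
T_\delta y=(\delta y',y_n),\qquad f_\delta=f\circ T_\delta,\qquad\eta=\eta(\delta)=\delta\log\frac1\delta.
\]

\begin{lemma}
\label{weaklimits}
The signed measures $\eta^{-1}(f_\delta-f_0)\,d\sigma$ and $\eta^{-1}\delta\|T_\delta u\|^{-1}d\sigma$ have uniformly bounded total variation. As $\delta\to0$, they tend weakly to $(a_++a_-)\langle\ell,u'\rangle\,d\sigma'$ and $2\,d\sigma'$, respectively.
\end{lemma}
\pf The functions $f_\delta-f_0$ and $\delta/\|T_\delta u\|$ are uniformly bounded, so the strip $|u_n|\leq\delta$ contributes $O(\delta)=o(\eta)$ to their $L_1$ norms. If $\pm u_n>\delta$, then $f_\delta(u)=f(\delta u'/|u_n|,\pm1)$, and Taylor's formula with \eqref{critical} gives
\[
f_\delta(u)-f_0(u)=a_\pm\langle\ell,u'\rangle\frac\delta{|u_n|}+O\Big(\frac{\delta^2}{u_n^2}\Big),\qquad
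\frac\delta{\|T_\delta u\|}=\frac\delta{|u_n|}+O\Big(\frac{\delta^2}{u_n^2}\Big).
\]
The error terms have integral $O(\delta)$. Finally, the restriction of $(|u_n|\log\frac1\delta)^{-1}d\sigma$ to each of the two sets $\{\pm u_n>\delta\}$ tends weakly to $\sigma'$. \QED

Consider the Euclidean space of pairs $(B,b)$, where $B$ is a symmetric $(n-1)\times(n-1)$ matrix and $b\in\R^{n-1}$. For $u\in\sfe$ and a positive $h\in C(\sfe)$, define elements of this space by
\[
p_\delta(u)=\Big(\frac\delta\eta\,\frac{u'\otimes u'}{\|T_\delta u\|},\ u_nu'\Big),\qquad
P_\delta(h)=\int p_\delta\,(h^{-n}-h_0^{-n})\,d\sigma,
\]
\[
P_0(h)=\Big(2\int u'\otimes u'\,(h^{-n}-h_0^{-n})\,d\sigma',\ \int u_nu'\,(h^{-n}-h_0^{-n})\,d\sigma\Big).
\]
Let $r=\frac14\min h_0$. By Lemma~\ref{weaklimits}, $P_\delta(h)$ is bounded uniformly in $\delta$ and in $h\geq r$. Also $\|\eta p_\delta\|\leq2$. Hence we can fix $\varepsilon>0$, independent of $\delta$, such that
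\begin{equation}
\label{positive}
f_{\delta,h}:=f_\delta-\varepsilon\eta\,\langle P_\delta(h),p_\delta\rangle\geq\tfrac12\min f\qquad\mbox{whenever $h\geq r$.}
\end{equation}
The modified energy and its limit are
\[
\Phi_\delta(h)=\int f_\delta h^{-n}\,d\sigma-\frac{\varepsilon\eta}2\|P_\delta(h)\|^2,\qquad
\Phi_0(h)=\int f_0h^{-n}\,d\sigma.
\]
For $g\in C(\sfe)$ we have
\begin{equation}
\label{derivative}
\frac d{dt}\Phi_\delta(h+tg)\Big|_{t=0}=-n\int g\,f_{\delta,h}\,h^{-n-1}\,d\sigma.
\end{equation}
By \eqref{positive}, $\Phi_\delta$ is decreasing with respect to the pointwise order on $\{h\geq r\}$. On this set, Lemma~\ref{weaklimits} gives $\Phi_\delta-\Phi_0=O(\eta)$ uniformly. More precisely, if $\delta\to0$ and the functions $k_\delta\geq r$ tend uniformly to a function $k$ that is even on the equator, then
\begin{equation}
\label{expansion}
\Phi_\delta(k_\delta)=\Phi_0(k_\delta)-\frac{\varepsilon\eta}2\|P_0(k)\|^2+o(\eta),
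\end{equation}
because $\int\langle\ell,u'\rangle k^{-n}d\sigma'=0$.

Next we choose the centre.

\begin{lemma}
\label{centre}
There are $\delta_0>0$ and $\rho\in(0,r/2)$ such that for $\delta\in[0,\delta_0)$ and $\|h-h_0\|_\infty\leq\rho$, the function $\xi\mapsto\Phi_\delta(h-\xi)$ is strictly convex on $2rB^n$, and its minimum point $\xi_\delta(h)$ satisfies $\|\xi_\delta(h)\|<r$. Both $\xi_\delta(h)$ and
\[
E_\delta(h)=\Phi_\delta(h-\xi_\delta(h))
\]
are continuous in $(\delta,h)$. Moreover, $E_\delta$ is decreasing in $h$, and $E_\delta(h-x)=E_\delta(h)$ whenever both sides are defined. For $\delta>0$, the derivative of $E_\delta$ at $h$ exists and equals that of $\Phi_\delta$ at $h-\xi_\delta(h)$.
\end{lemma}
\pf If $\|h-h_0\|_\infty\leq r/2$ and $\|\xi\|\leq2r$, then $h-\xi\geq r$. The Hessian in $\xi$ is
\[
n(n+1)\int u\otimes u\,f_0\,(h-\xi)^{-n-2}\,d\sigma+O(\eta),
\]
which is uniformly positive definite for small $\delta$. So the minimum point is unique, and hence continuous in $(\delta,h)$. As $\xi_0(h_0)=o$ by \eqref{model}, we can choose $\delta_0$ and $\rho$ as required. Monotonicity is inherited from $\Phi_\delta$, and differentiability follows from the implicit function theorem.

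If $h$ and $h-x$ are both admissible, then $\|x\|\leq2\rho<r$. Thus $\xi_\delta(h)-x$ is a critical point in $2rB^n$ for the problem associated with $h-x$, and it is the minimum point. \QED

Let $\mathcal N$ be the set of convex bodies $K$ with $V(K)=V_0$ and $\|h_K-h_0\|_\infty\leq\rho$. It is compact by the Blaschke selection theorem.

\begin{prop}
\label{extremal}
For small $\delta>0$, the function $K\mapsto E_\delta(h_K)$ attains its maximum over $\mathcal N$ at a body $K^\delta$ with $\xi_\delta(h_{K^\delta})=o$, and $K^\delta\to K_0$ as $\delta\to0$.
\end{prop}
\pf Let $L^\delta\in\mathcal N$ be any maximizer, with support function $l_\delta$. It is enough to prove that $l_\delta-\xi_\delta(l_\delta)\to h_0$. Indeed, $K^\delta=L^\delta-\xi_\delta(l_\delta)$ then lies in $\mathcal N$ for small $\delta$ and has the same energy. By compactness, we may work along a sequence $\delta\to0$ for which $l_\delta$ tends to the support function $l$ of a body in $\mathcal N$. Set $h=l-\xi_0(l)$. We have to show that $h=h_0$.

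For $K\in\mathcal N$, the point $\xi_0(h_K)$ is the unique minimum point of the strictly convex function $\Phi_0(h_{K-\xi})$ on the whole of ${\rm int}\,K$. By Proposition~\ref{twovalued},
\[
E_0(h_K)\leq nV_0=E_0(h_0),
\]
and equality implies that $h_K-\xi_0(h_K)$ has the form \eqref{family}. Passing to the limit in $E_\delta(l_\delta)\geq E_\delta(h_0)$, we conclude that $h$ has this form. In particular, $h$ is even on the equator.

We now apply \eqref{expansion} twice. On the one hand,
\[
E_\delta(l_\delta)\leq\Phi_\delta(l_\delta-\xi_0(l_\delta))\leq nV_0-\frac{\varepsilon\eta}2\|P_0(h)\|^2+o(\eta).
\]
On the other hand, $\xi_\delta(h_0)\to o$ and $P_0(h_0)=0$, so
\[
E_\delta(l_\delta)\geq E_\delta(h_0)=\Phi_0(h_0-\xi_\delta(h_0))+o(\eta)\geq nV_0+o(\eta).
\]
Therefore $P_0(h)=0$, and Lemma~\ref{moments} gives $h=h_0$. \QED

\section{The variational formula and the size of the multipliers}
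\label{secvariation}

For a positive $h\in C(\sfe)$, let $[h]$ be the largest convex body whose support function is at most $h$. It depends continuously on $h$. Alexandrov's lemma \cite[Lemma 7.5.3]{SCH} states that if $o\in{\rm int}\,K$ and $g\in C(\sfe)$, then $V([h_K+tg])$ has derivative $\int g\,dS_K$ at $t=0$.

Write $h^\delta$ for the support function of $K^\delta$, and $f^\delta=f_{\delta,h^\delta}$.

\begin{prop}
\label{EL}
For small $\delta>0$, we have $h^\delta\in\mathcal S$, and $F(h^\delta)$ is a constant multiple of $f^\delta$.
\end{prop}
\pf Fix $g\in C(\sfe)$, and choose $\beta(t)>0$ so that $K(t)=\beta(t)[h^\delta+tg]$ has volume $V_0$. Then $\beta(0)=1$ and $\beta'(0)=-\frac1{nV_0}\int g\,dS_{K^\delta}$. By Proposition~\ref{extremal}, $\|h^\delta-h_0\|_\infty<\rho$, and hence $K(t)\in\mathcal N$ for small $|t|$. Since $E_\delta$ is decreasing,
\[
E_\delta\big(\beta(t)(h^\delta+tg)\big)\leq E_\delta(h_{K(t)})\leq E_\delta(h^\delta).
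\]
The left-hand side is differentiable at $t=0$ and is maximal there. By \eqref{derivative} and Lemma~\ref{centre},
\[
\int g\,f^\delta(h^\delta)^{-n-1}\,d\sigma=\frac{\int f^\delta(h^\delta)^{-n}\,d\sigma}{nV_0}\int g\,dS_{K^\delta}.
\]
Thus $h^\delta$ is a weak solution for a positive multiple of $f^\delta$. This function is smooth, and positive by \eqref{positive}, so Lemma~\ref{basic}(i) applies. \QED

Returning to the original variables, we obtain the density statement.

\begin{theorem}
\label{density}
For every positive $f\in C^\infty(\sfe)$, there are $h_j\in\mathcal S$ such that $F(h_j)\to f$ in $C^1(\sfe)$ and $\max h_j/\min h_j\to\infty$.
\end{theorem}
\pf Let $(B,b)=-\varepsilon P_\delta(h^\delta)$. This pair depends on $\delta$, and it tends to zero because $h^\delta\to h_0$. In terms of functions homogeneous of degree zero,
\[
f^\delta=(f+\psi_\delta)\circ T_\delta+\eta\chi_b,\qquad
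\psi_\delta(y)=\frac{\langle By',y'\rangle}{\|y\|\sqrt{\|y'\|^2+\delta^2y_n^2}},\qquad
\chi_b(y)=\frac{y_n\langle b,y'\rangle}{\|y\|^2}.
\]
The square root is at least $\|y'\|$, and its gradient has norm at most one. Hence
\begin{equation}
\label{psismall}
\|\psi_\delta\|_{C^1}\leq C(n)\|B\|\to0.
\end{equation}

We claim that
\begin{equation}
\label{bsmall}
\eta\|b\|=o(\delta).
\end{equation}
By Proposition~\ref{EL} and \eqref{KW}, we have $\int u_n\,D'f^\delta\,(h^\delta)^{-n}d\sigma=o$. For any $g\in C^1(\sfe)$, the vector
\[
\frac1\delta\,u_n\,D'(g\circ T_\delta)(u)=\frac{u_n}{\|T_\delta u\|}\,D'g\Big(\frac{T_\delta u}{\|T_\delta u\|}\Big)
\]
has norm at most $\|g\|_{C^1}$, and it tends to $\pm D'g(\pm e_n)$ on $\Omega_\pm$. Dominated convergence, \eqref{psismall}, \eqref{critical} and \eqref{model} give
\[
\frac1\delta\int u_n\,D'\big((f+\psi_\delta)\circ T_\delta\big)\,(h^\delta)^{-n}\,d\sigma\ \to\
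\Big(a_+\int_{\Omega_+}h_0^{-n}d\sigma-a_-\int_{\Omega_-}h_0^{-n}d\sigma\Big)\ell=o.
\]
It follows that $\eta N_\delta b=o(\delta)$, where $N_\delta$ is the linear map $z\mapsto\int u_nD'\chi_z\,(h^\delta)^{-n}d\sigma$ of $\R^{n-1}$. By \eqref{div}, the limit of $N_\delta$ is the map
\[
z\mapsto\int u_nD'\chi_z\,h_0^{-n}\,d\sigma=n\int u_n^2\,\langle z,u'\rangle\,u'\,h_0^{-n-2}\,d\sigma,
\]
which is positive definite. This proves \eqref{bsmall}.

By \eqref{equivariance}, a suitable multiple $\tilde h^\delta\in\mathcal S$ of $h^\delta\circ T_\delta^{-1}$ satisfies
\[
F(\tilde h^\delta)=f+\psi_\delta+\eta\,\chi_b\circ T_\delta^{-1}.
\]
The last term has $C^1$ norm at most $C(n)\eta\|b\|/\delta$. So $F(\tilde h^\delta)\to f$ in $C^1$ by \eqref{psismall} and \eqref{bsmall}. Finally, $\tilde h^\delta(e_1)/\tilde h^\delta(e_n)=h^\delta(e_1)/(\delta h^\delta(e_n))\to\infty$. \QED

\section{Non-degenerate solutions}
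\label{secnondeg}

For $h\in\mathcal S$, let $L_h:C^{2,1/2}(\sfe)\to C^{0,1/2}(\sfe)$ be the derivative of $F$ at $h$. It is a second order elliptic operator, and it is Fredholm of index zero. We call $h$ \emph{non-degenerate} if $L_h$ is invertible.

\begin{lemma}
\label{nondegdense}
The non-degenerate functions are dense in $\mathcal S$ in the $C^\infty$ topology.
\end{lemma}
\pf Suppose that one non-degenerate $h_1\in\mathcal S$ is known, and let $h\in\mathcal S$. The Fredholm operators $L_{(1-t)h+th_1}$ depend polynomially on $t$. By the analytic Fredholm theorem, they are invertible for all but finitely many $t\in[0,1]$. So it suffices to find $h_1$.

Let $Y$ be the restriction to $\sfe$ of the harmonic polynomial $\widetilde Y(x)=\sum_ix_i^4-\frac3{n+2}\|x\|^4$. We show that $1+tY$ is non-degenerate for small $t>0$. Note that $L_1=\Delta+2n$, where $\Delta$ is the spherical Laplacian. Its kernel consists of the functions $q_B(u)=\langle Bu,u\rangle$ with $B$ symmetric and traceless. As $\Delta Y=-4(n+2)Y$,
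\begin{equation}
\label{FY}
F(1+tY)=1-(2n+8)\,tY+O(t^2)\qquad\mbox{in $C^1(\sfe)$.}
\end{equation}

Suppose that $1+tY$ is degenerate along a sequence $t\to0^+$. Choose $\phi_t$ with $\|\phi_t\|_\infty=1$ in the kernel of the formal adjoint of $L_{1+tY}$. By Schauder estimates, a subsequence tends uniformly to some $q_B\neq0$. Let $A$ be symmetric and traceless. Differentiating \eqref{equivariance} along $T=e^{sA}$ gives $L_h\langle Au,Dh\rangle=\langle Au,\nabla F(h)\rangle$. Thus $\phi_t$ is orthogonal to $\langle Au,\nabla F(1+tY)\rangle$, and \eqref{FY} yields
\[
0=\int q_B\langle Au,\nabla Y\rangle\,d\sigma=\frac12\int q_B\langle\nabla q_A,\nabla Y\rangle\,d\sigma=(n+2)\int q_Aq_BY\,d\sigma.
\]
For a homogeneous quartic polynomial $R$, the integral $\int RY\,d\sigma$ is a fixed positive multiple of the number $\widetilde Y(\partial)R$. For $R=q_Aq_B$ this number is
\[
24\Big(\sum_iA_{ii}B_{ii}-\frac2{n+2}\,{\rm tr}\,AB\Big).
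\]
Taking for $A$ the diagonal part of $B$, we see that this part vanishes. Taking $A=B$ then gives $B=0$, a contradiction. \QED

The map used in the next proof is a weighted form of Petty's curvature image (see \cite[Section 10.5]{SCH} and Ivaki \cite{Iva}). We need two classical facts about the Minkowski problem. First, if $S_{K_j}\to S_K$ weakly for convex bodies with a common Steiner point, then $K_j\to K$ (see \cite[Chapter 8]{SCH}). Second, set
\[
\mathcal X=\Big\{g\in C^{0,1/2}(\sfe):\ \int u\,g(u)\,d\sigma=o\Big\}.
\]
At any $h\in\mathcal S$, the derivative of $h\mapsto\det(\nabla^2h+hI)$ annihilates the linear functions and is an isomorphism from $\mathcal X\cap C^{2,1/2}$ onto $\mathcal X$ (see Cheng, Yau \cite{CY}).

\begin{prop}
\label{stable}
Let $h_*\in\mathcal S$ be non-degenerate, let $d\mu_*=F(h_*)\,d\sigma$, and let $\zeta\in(0,\min h_*)$. Then for every $\mu$ in some neighbourhood of $\mu_*$ in $\mathcal M$, equation \eqref{eqmu} has a solution $K$ with $\|h_K-h_*\|_\infty<\zeta$.
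\end{prop}
\pf Let $\mathcal B$ be a small closed ball around $h_*$ in the affine space $h_*+\mathcal X$. It is compact in the uniform norm. Let $h\in\mathcal B$, and let $\mu$ be close to $\mu_*$, so that $\mu$ is not concentrated on a great subsphere. Then $\int(h-\xi)^{-n}d\mu$ is a strictly convex function of $\xi$ for $\|\xi\|\leq\frac12\min h_*$. Its minimum point $\xi(h,\mu)$ is continuous with respect to uniform convergence of $h$ and weak convergence of $\mu$. We have $\xi(h_*,\mu_*)=o$, because $h_*^{-n-1}d\mu_*$ is a surface area measure. By shrinking $\mathcal B$ and the neighbourhood of $\mu_*$, we ensure that the minimum point is interior and that $\|h-\xi(h,\mu)-h_*\|_\infty<\zeta$.

The measure $(h-\xi(h,\mu))^{-n-1}d\mu$ therefore has barycentre $o$. By Minkowski's theorem, it is the surface area measure of a unique body whose support function lies in $h_*+\mathcal X$. Call this support function $\Theta_\mu(h)$. If $\Theta_\mu(h)=h$, then $h-\xi(h,\mu)$ is the support function of the desired $K$.

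Uniformly convergent support functions are uniformly Lipschitz, so they converge in $C^{0,1/2}$. Hence $\Theta_\mu(h)\in h_*+\mathcal X$ is jointly continuous with respect to uniform convergence of $h$ and weak convergence of $\mu$. It follows that each $\Theta_\mu$ is a compact map on $\mathcal B$, and that
\begin{equation}
\label{uniform}
\sup_{h\in\mathcal B}\|\Theta_\mu(h)-\Theta_{\mu_*}(h)\|_{C^{0,1/2}}\to0\qquad\mbox{as $\mu\to\mu_*$.}
\end{equation}

The map $\Theta_{\mu_*}$ fixes $h_*$. By the implicit function theorem, $\xi(\cdot,\mu_*)$ is smooth. By the inverse function theorem and the uniqueness in Minkowski's theorem, $\Theta_{\mu_*}$ is smooth near $h_*$ as a map into $C^{2,1/2}$. Suppose that its derivative at $h_*$ fixes $g\in\mathcal X$, and let $x$ be the derivative of $\xi(\cdot,\mu_*)$ at $h_*$ in the direction $g$. Differentiating
\[
\det\big(\nabla^2\Theta_{\mu_*}(h)+\Theta_{\mu_*}(h)I\big)=F(h_*)\,(h-\xi(h,\mu_*))^{-n-1}
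\]
gives $L_{h_*}(g-x)=0$. Thus $g$ is linear, and $g=0$ since $g\in\mathcal X$.

Consequently, $h_*$ is an isolated fixed point of $\Theta_{\mu_*}$ with Leray-Schauder index $\pm1$. By \eqref{uniform} and the stability of the degree, $\Theta_\mu$ has a fixed point in $\mathcal B$ for all $\mu$ near $\mu_*$. \QED

\section{The proof of Theorem~\ref{main}}
\label{secmain}

Let $\mathcal U_m$ be the interior in $\mathcal M$ of the set of measures for which \eqref{eqmu} has at least $m$ solutions containing $o$ in their interior. Then (i) holds by definition. Let $\mathcal F_m$ be the set of positive $C^\infty$ functions for which \eqref{eqf} has at least $m$ non-degenerate solutions. Proposition~\ref{stable} shows that $f\,d\sigma\in\mathcal U_m$ for $f\in\mathcal F_m$. To prove (ii), we check by induction that $\mathcal F_m$ is dense among the positive functions in $C^1(\sfe)$. This is clear for $m=0$.

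Let $f\in\mathcal F_{m-1}$, and let $\mathcal O$ be a sufficiently small open $C^1$ neighbourhood of $f$. By the inverse function theorem and Lemma~\ref{basic}(i), there is $R$ such that every smooth function in $\mathcal O$ has $m-1$ non-degenerate solutions $h$ with $\max h/\min h<R$. Theorem~\ref{density} provides $h\in\mathcal S$ with $F(h)\in\mathcal O$ and $\max h/\min h>R$. By Lemma~\ref{nondegdense}, we may take $h$ non-degenerate. Then $F(h)\in\mathcal F_m\cap\mathcal O$, completing the induction.

If $f$ is even, then so are $f_\delta$, $p_\delta$ and $h_0$. In this case we maximize over the origin-symmetric members of $\mathcal N$, and use even $g$ in Proposition~\ref{EL}, which suffices because both measures there are even. The function $Y$ in Lemma~\ref{nondegdense} is even, and the inverse function theorem and the degree argument can be applied in the subspaces of even functions. This proves the last assertion. \QED

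\noindent\emph{Proof of Corollary~\ref{embedding}. } Let $f=1/\kappa$. If $f$ is constant, then a sphere will do. Otherwise, Theorem~\ref{main} gives a smooth $g$ with $\min f<g<\max f$ and $g\,d\sigma\in\mathcal U_1$. Write $g=\theta\max f+(1-\theta)\min f$ with $\theta:\sfe\to(0,1)$.

For $j\geq1$, divide $\sfe$, up to a null set, into finitely many open cells of diameter less than $1/j$. In each cell $\Gamma$, choose finitely many small disjoint closed caps that cover all but measure $\sigma(\Gamma)/j$ of it. Colour them red or blue so that the red ones have total measure within $2\sigma(\Gamma)/j$ of $\int_\Gamma\theta\,d\sigma$.

There is a diffeomorphism $\Psi_j$ of $\sfe$ taking the red caps into $\{f>\max f-1/j\}$ and the blue caps into $\{f<\min f+1/j\}$. Indeed, we can shrink each cap towards its centre, and for $n\geq3$ diffeomorphisms act transitively on $k$-tuples of distinct points of $\sfe$ for every $k$. By construction, $(f\circ\Psi_j)\,d\sigma\to g\,d\sigma$ weakly. Since $\mathcal U_1$ is open, for large $j$ there is $h\in\mathcal S$ with $F(h)=f\circ\Psi_j$. The embedding $X=Dh\circ\Psi_j^{-1}$ has the required curvature. \QED

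\section{The proof of Theorem~\ref{sharp}}
\label{secsharp}

For a non-even $f$ close to $f_*$, the identity \eqref{KW} contains an error that could exceed the main term by a logarithmic factor. We remove this factor by showing that a solution is almost even on the equator if the data depend only weakly on $y'$.

The test function in the proof comes from the work of Ivaki and Milman \cite{IM} on constant data. We combine it with the following theorem of Figalli, Maggi and Pratelli \cite{FMP}. If $K$ and $L$ are convex bodies and $s=(V(K)/V(L))^{1/n}$, then
\begin{equation}
\label{FMP}
\int h_L\,dS_K\geq nV(K)^{\frac{n-1}n}V(L)^{\frac1n}\left(1+c(n)\min_{x\in\R^n}\frac{V(K\triangle(x+sL))^2}{V(K)^2}\right),
\end{equation}
where $c(n)>0$.

\begin{lemma}
\label{almosteven}
Let $k=h_K\in C^3(\sfe)$ satisfy $1\leq k\leq R$ and $F(k)\geq1/R$, and assume that $\gamma=\int\|D'F(k)\|\,d\sigma\leq1$. Then
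\[
|k(u)-k(-u)|\leq C(n,R)\,\gamma^{\frac1{2n+2}}\qquad\mbox{for $u\in\sfe\cap e_n^\bot$.}
\]
\end{lemma}
\pf Constants $C$ depend only on $n$ and $R$. Let $W=\nabla^2k+kI$, which is the restriction of $D^2k$ to the tangent space and is positive definite. Fix $i<n$, and set $g=\partial_ik$ and $\phi=kg$. For small $|t|$, the function $k+t\phi$ is the support function of a body $K(t)$; let $v(t)$ be its volume. As the cofactor matrix of $W$ is divergence free, integration by parts gives
\[
v'(0)=\int kg\,dS_K,\qquad
v''(0)=\int\big((n-1)kg^2-k^2\langle W^{-1}\nabla g,\nabla g\rangle\big)\,dS_K.
\]
Here $\nabla g=D^2k\,e_i$, so $\langle W^{-1}\nabla g,\nabla g\rangle=\partial_i^2k$. Using $dS_K=F(k)k^{-n-1}d\sigma$ and \eqref{div}, we find
\begin{align*}
v'(0)&=-\frac1{n-1}\int F(k)\,\partial_i(k^{1-n})\,d\sigma=\frac1{n-1}\int\partial_iF(k)\,k^{1-n}\,d\sigma,\\
v''(0)&=-\int F(k)\,\partial_i(k^{1-n}\partial_ik)\,d\sigma=\int\partial_iF(k)\,k^{1-n}\partial_ik\,d\sigma.
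\end{align*}
Thus $|v'(0)|+|v''(0)|\leq C\gamma$.

Apply \eqref{FMP} with $L=K(t)$. The left-hand side is $nv(0)+tv'(0)$. Expanding to second order in $t$, we obtain points $x_t$ such that, with $s_t=(v(0)/v(t))^{1/n}$,
\[
\limsup_{t\to0^+}\frac1t\,V\big(K\triangle(x_t+s_tK(t))\big)\leq C\sqrt\gamma.
\]
In particular $V(K\triangle(x_t+K))=O(t)$, so $x_t=O(t)$. Let $x_t/t\to x$ along a sequence. Along it, the support function of $x_t+s_tK(t)$ is $k+t\psi+o(t)$ in $C^2$, where
\[
\psi=\phi-\frac{v'(0)}{nv(0)}\,k+\langle x,\cdot\rangle.
\]
The boundary moves with normal velocity $\psi$, so the quotient above tends to $\int|\psi|\,dS_K$. Since $dS_K\geq R^{-n-2}d\sigma$, we get $\int|\phi+\langle x,\cdot\rangle|\,d\sigma\leq C\sqrt\gamma$.

Put $G(y)=k(y)^2-k(-y)^2$. Then $\partial_iG(y)=2\phi(y)+2\phi(-y)$, and the linear function cancels in this sum. By homogeneity, the integral of $\|D'G\|$ over the cylinder $B^{n-1}\times[-1,1]$ is at most $C\sqrt\gamma$. The Poincar\'e inequality on the horizontal sections gives the same bound for the $L_1$ norm of $G(y',y_n)-G(-y',y_n)$ on the cylinder. This function is $C$-Lipschitz, so its maximum modulus is at most $C(\sqrt\gamma)^{1/(n+1)}$. For $y_n=0$ it equals $2G(y',0)$, and the lemma follows. \QED

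We turn to Theorem~\ref{sharp}. Suppose that $f_j\to f_*$ in $C^{1,\alpha}(\sfe)$, and that each $f_j$ admits a weak solution $h_j$. Below, $c,C>0$ are independent of $j$. By Lemma~\ref{basic}, $h_j\in C^3$, and there is a positive definite symmetric $T_j$ with largest eigenvalue one such that a multiple $k_j$ of $h_j\circ T_j$ satisfies $1\leq k_j\leq C$. By \eqref{equivariance}, $F(k_j)=\lambda_j\,f_j\circ T_j$ for some $\lambda_j>0$. We have $c\leq\lambda_j\leq C$, because $\frac1n\int F(k_j)k_j^{-n}d\sigma$ is the volume of the body with support function $k_j$.

Let $A={\rm diag}(d_1,\dots,d_n)$, and write $\mathcal Ag(y)=\langle Ay,Dg(y)\rangle$ for $g$ homogeneous of degree zero. By \eqref{KW} and \eqref{change},
\begin{equation}
\label{KWj}
\int(\mathcal Af_j)(T_ju)\,k_j(u)^{-n}\,d\sigma(u)=0.
\end{equation}
On the other hand,
\begin{equation}
\label{Afstar}
\mathcal Af_*(u)=2\sum_{i<l}(d_i-d_l)^2u_i^2u_l^2\qquad\mbox{for $u\in\sfe$.}
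\end{equation}
We may assume that $T_j\to T\neq0$. It follows from \eqref{KWj} that $(\mathcal Af_*)(Tu)=0$ for almost all $u$. So the range of $T$ is a coordinate axis, say $\R e_n$. After applying rotations that tend to the identity, which preserves the convergence $f_j\to f_*$, we may assume that
\[
T_jy=(M_jy',y_n),
\]
where the largest eigenvalue $\delta_j$ of $M_j$ tends to zero. Let $v_j\in e_n^\bot$ be a corresponding unit eigenvector.

By \eqref{Afstar}, $\mathcal Af_*(u)\geq c\|u'\|^2u_n^2$. Hence $(\mathcal Af_*)(T_ju)\geq c$ on the set where $|\langle u,v_j\rangle|\geq\frac12$ and $\delta_j\leq u_n\leq2\delta_j$. Therefore
\begin{equation}
\label{mainterm}
\int(\mathcal Af_*)(T_ju)\,k_j^{-n}\,d\sigma\geq c\,\delta_j.
\end{equation}

Next, $\|T_ju\|^2\geq\delta_j|\langle u,v_j\rangle u_n|$, and the function $|\langle u,v_j\rangle u_n|^{-1/2}$ is integrable on $\sfe$. Thus
\[
\int\|D'F(k_j)\|\,d\sigma\leq C\int\frac{\delta_j}{\|T_ju\|}\,d\sigma\leq C\sqrt{\delta_j}.
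\]
As $k_j$ is $C$-Lipschitz, Lemma~\ref{almosteven} implies
\begin{equation}
\label{reflection}
|k_j(u',u_n)-k_j(-u',u_n)|\leq C\big(\delta_j^{\frac1{4n+4}}+|u_n|\big)\qquad\mbox{for $u\in\sfe$.}
\end{equation}

Let $g_j=f_j-f_*$ and $\varepsilon_j=\|g_j\|_{C^{1,\alpha}}$. Euler's identity gives $\mathcal Ag_j=\sum_{i<n}(d_i-d_n)u_i\,\partial_ig_j$. So there are $z_j^\pm\in\R^{n-1}$ with $\|z_j^\pm\|\leq C\varepsilon_j$ and
\[
|\mathcal Ag_j(u)-\langle z_j^\pm,u'\rangle|\leq C\varepsilon_j\|u'\|^{1+\alpha}\qquad\mbox{for $u\in\Omega_\pm$.}
\]
We use this at the point $T_ju/\|T_ju\|$. Its horizontal part $M_ju'/\|T_ju\|$ is odd in $u'$ and has norm at most $\tau_j(u)=\min\{1,\delta_j/|u_n|\}$. Pairing $(u',u_n)$ with $(-u',u_n)$ in the linear term and using \eqref{reflection}, we obtain
\begin{align*}
\Big|\int(\mathcal Ag_j)(T_ju)\,k_j^{-n}\,d\sigma\Big|
&\leq C\varepsilon_j\int\Big(\tau_j^{1+\alpha}+\tau_j|u_n|+\tau_j\,\delta_j^{\frac1{4n+4}}\Big)\,d\sigma\\
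&\leq C\varepsilon_j\,\delta_j\Big(1+\delta_j^{\frac1{4n+4}}\log\frac1{\delta_j}\Big)=o(\delta_j).
\end{align*}
Together with \eqref{mainterm}, this contradicts \eqref{KWj}. \QED

\noindent\emph{Proof of Corollary~\ref{notsufficient}. } The points $\pm e_i$ are non-degenerate critical points of $f_*$. Let $\Psi$ be a diffeomorphism of $\sfe$ that fixes $e_1,\dots,e_n$ and takes $-e_1$ to a point $v$ with no zero coordinate. If $\Psi$ is close enough to the identity in $C^2$, then $f=f_*\circ\Psi^{-1}$ admits no solution by Theorem~\ref{sharp}.

Suppose that $\langle Au,\nabla f\rangle$ does not change sign for some matrix $A$. At a critical point $z$ of $f$ this function vanishes, and hence so does its gradient. That gradient is $\nabla^2f(z)$ applied to the tangential part of $Az$. Thus every non-degenerate critical point of $f$ is an eigenvector of $A$. In particular $e_1,\dots,e_n$ and $v$ are eigenvectors, and $A$ is a multiple of the identity. \QED

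\end{document}
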